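# Proportional Fairness Is Scalable on Every Polytope under Poisson Arrivals

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask whether one online algorithm can be near-optimal in every scheduling environment. In polytope scheduling, where the vector of processing rates may be any point of a given packing polytope, this is impossible for adversarial inputs: a constant competitive ratio for total flow time needs a speed that grows with the instance. We show that it is possible when jobs arrive by a Poisson process. For every polytope and arbitrary job sizes, Proportional Fairness with speed $1+\epsilon$ has expected total flow time at most $O(\epsilon^{-10})$ times that of the offline optimum. The algorithm knows neither sizes nor arrival rates, the optimum knows the whole input, and the hidden constant is absolute.

The proof compares both schedules with one static quantity, the logarithm of a partition function built from volumes of polar bodies. This quantity also characterizes the optimal mean delay of every network, and it shows that Balanced Fairness is scalable too. Some extra speed is necessary for every online algorithm, and the theorem does not extend to weighted Proportional Fairness.

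## 1 Introduction

Processors, links and radio channels are shared among jobs whose arrivals are not known in advance. The usual measure of a sharing rule is flow time, the time from a job's release to its completion. Online algorithms are rarely competitive for this objective against an offline optimum with the same resources, so one gives them extra speed [KP00]. An algorithm is *scalable* if speed $1+\epsilon$ suffices for a competitive ratio that depends only on $\epsilon$.

A central aim of the area is a *meta-algorithm*, a single rule that works in many environments. Im, Kulkarni and Munagala [IKM18] introduced polytope scheduling as a common language and proposed Proportional Fairness (PF) as such a rule. Chen, Im and Petety [CIP25] proved that gradient descent on the residual optimum is scalable under a substitutes condition, and asked what can be done beyond it. Jäger, Lindermayr and Zondervan [JLZ26b] gave a scalable non-clairvoyant algorithm for a larger class. They also proved that some restriction is unavoidable. On general polytopes with $n$ adversarial jobs, a constant ratio needs speed $\Omega(\log n/\log\log n)$, even for unit weights and randomized clairvoyant algorithms.

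Yet PF is the standard model of bandwidth sharing in networks that have no substitutes structure [KMT98, MR00]. That literature assumes Poisson arrivals. To our knowledge, it has been open whether PF, or any rule that ignores job sizes, keeps the mean delay within a factor of the optimum that is independent of the network. We prove that PF does so with speed $1+\epsilon$, with no condition on the polytope.

**Roadmap.** Section 1.1 states the results informally, and Section 1.2 explains the proof. Section 2 defines the model, Section 3 states the theorems, and Section 4 proves them. Section 5 gives consequences for networks, and Section 6 covers other related work. The appendices contain three negative results.

### 1.1 Informal Description of Our Results and Contributions

**Polytope Scheduling.** At each time, the scheduler picks a vector of processing rates from a downward-closed convex set $\mathcal P$. A job leaves once it has received work equal to its size. PF picks the rates that maximize the product of the rates of the alive jobs. We assume that jobs are drawn independently from an unknown distribution and arrive by a Poisson process on $[0,T]$. The objective is expected total flow time.

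1. **A Meta-algorithm That Is Scalable on Every Polytope.** PF is $(1+\epsilon)$-speed $O(\epsilon^{-10})$-competitive against the offline optimum. The bound does not depend on the polytope, its dimension, the sizes, the load or $T$. With adversarial arrivals, PF needs speed 2 even on one machine [Edm00].

| Environment | PF, adversarial | Best known, adversarial | PF, Poisson (this paper) |
|---|---|---|---|
| Polymatroids, unrelated machines | $2+\epsilon$ [JLZ26a] | $1+\epsilon$ [AGK12, CIP25, JLZ26b] | $1+\epsilon$ |
| Matchings in a graph | $4+\epsilon$ [JLZ26a] | $2+\epsilon$ [DM20, JLZ26b] | $1+\epsilon$ |
| $D$ arbitrary resources | $O(\log D)$ [JLZ26b] | $O(\log D)$, with $\Omega(\sqrt{\log D})$ necessary [JLZ26b] | $1+\epsilon$ |

*Table 1: Speed that suffices for an $O_\epsilon(1)$ ratio for total flow time. The adversarial upper bounds also allow weights.*

2. **Reduction to a Static Quantity.** We define a partition function $Z$ from the polytope and the arrival rates, and call $\ln Z$ the *free energy*. Up to a $1+\epsilon$ change of speed and $\mathrm{poly}(1/\epsilon)$ factors, it is the optimal mean number of jobs in the system.

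3. **Limits.** Every online algorithm has ratio $\Omega(1/\epsilon)$ at speed $1+\epsilon$ (Appendix A), so extra speed cannot be avoided. Weighted PF is not competitive at any speed below 2 (Appendix B), so our restriction to unit weights is necessary for PF.

### 1.2 Overview of Our Approach

Let $h(y)=\max_{z\in\mathcal P}y\cdot z$ be the value of the system's capacity at job prices $y$. Our running example is a single machine, where $h(y)=\max_j y_j$ and PF is Round-Robin.

#### 1.2.1 Free Energy Bounds Proportional Fairness (Theorem 3.2)

Price an alive job at $y_j=1/x_j$, where $x_j$ is its rate. On one machine of speed $\sigma$ with $N$ alive jobs, all prices equal $N/\sigma$. The identity $h(y)=N/\sigma$ holds on every polytope. Hence $H=\int h(y(t))\,dt$ equals $\mathrm{ALG}/\sigma$.

Pretend that the price path of each job type were fixed in advance. A job of size $p$ released at a random time would then have mean flow time at most $p$ times the average price (Lemma 4.3). For a feasible load, summing over jobs would give $\mathrm{ALG}\le H=\mathrm{ALG}/\sigma$, which is absurd. So the cost of PF comes from the dependence of prices on arrivals. In a general polytope this dependence can be erratic.

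We bound its effect by taking a supremum over *all* price paths. An exchange argument (Lemma 4.1) then replaces the flow times, one job at a time, by simpler quantities. What remains is a question about a single instant: how well can prices be fitted to a Poisson sample? A first-moment calculation bounds the answer in terms of $\ln Z$. On one machine with load $\rho<s$, the partition function with parameter $s$ is $1/(1-\rho/s)$.

#### 1.2.2 Free Energy Bounds the Optimum from Below (Theorem 3.3)

A first-moment bound could be far too large. Moreover, the offline schedule can wait for rare moments when a job is cheap, so prices certify a lower bound only if they persist.

The partition function defines a probability distribution on price vectors. We sample from it by scanning candidates from high to low, so that high candidates are decided independently of low ones. We then freeze each decision for a time comparable to the candidate's height. The resulting path has the right distribution at each instant, and its prices persist. A second use of the exchange argument turns it into a lower bound.

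### 1.3 Applications

PF is scalable under Poisson arrivals in each of the following settings.

**Bandwidth Sharing and Multi-Resource Scheduling.** A job needs fixed amounts of several resources per unit of rate, and may have a rate cap. The ratio is independent of the number of resources and of route lengths.

**Switches and Interference Graphs.** The jobs run at one time form a matching, or an independent set, in a given graph.

**Matroid Intersection.** The jobs run at one time are independent in several matroids. The case of two matroids is a question of [CIP25]. In our model, any number is allowed.

**Broadcast Scheduling.** The server is shared among pages, and all requests for one page can be processed together.

### 1.4 Comparison with the Previous Work

The guarantees of [IKM18, CIP25, JLZ26a, JLZ26b] allow adversarial arrivals and weights, and ours does not. In exchange, they restrict the polytope or need growing speed. The choice of algorithm still matters in our model: gradient descent has an unbounded ratio at every speed (Appendix C).

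In queueing theory, PF is known to be maximally stable under various assumptions on sizes [BM01, Mas07, PTFA12]. Heavy-traffic bounds for a fixed network appear in [WMSY22]. Shah, Walton and Zhong [SWZ14] bound queue sizes in terms of the number of constraints, which is optimal for switches in heavy traffic. Our bound compares with the optimum of the given instance, which may be far smaller than the number of constraints.

Several ingredients have known origins. Prices and weak duality are the basis of dual fitting [AGK12, IKM18, JLZ26b]. Replacing one coordinate at a time inside a supremum follows the proof of the contraction principle [LT91]. Lemma 4.6 is an explicit form of Poisson domination for repulsive point processes [GK97]. Normalizing constants are the standard tool for product-form networks [BP03]. PF has no product form in general, and we do not use one for it.

### 1.5 Future Work

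- Is some other non-clairvoyant algorithm scalable for *weighted* flow time on every polytope under Poisson arrivals?
- What is the right dependence on $\epsilon$? We have not optimized the exponent 10.
- What speed is needed when the jobs are random but their release times are adversarial?

## 2 Preliminaries

### 2.1 Common Notation

We write $x^+=\max\{x,0\}$ and set $1/0=\infty$. The symbol $|\cdot|$ denotes the cardinality of a finite set or the Lebesgue measure of a set of times.

### 2.2 Problem Definition and Scheduling Primitives

**Environment.** There is a countable set of job *types*. Type $i$ has a size $p_i>0$ and an arrival rate $\lambda_i$, with $\Lambda=\sum_i\lambda_i<\infty$. Countability only spares us measurability assumptions, and no constant depends on the types.

Every finite set $J$ of jobs has a compact, convex, downward-closed set $\mathcal P_J\subseteq\mathbb R_+^J$ that contains a strictly positive vector. It depends only on the types of the jobs. For $J'\subseteq J$, the set $\mathcal P_{J'}$ consists of the vectors of $\mathcal P_J$ supported on $J'$. We therefore drop the subscript.

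**Arrivals and Schedules.** Jobs of type $i$ arrive on $[0,T]$ by a Poisson process of rate $\lambda_i$, independently across types. Given the set of jobs and their types, the release times $r_j$ are independent and uniform on $[0,T]$.

A schedule of speed $\sigma$ chooses measurable rates $x(t)\in\sigma\mathcal P$. Job $j$ completes at the first time $C_j$ with $\int_{r_j}^{C_j}x_j=p_j$, and its flow time is $F_j=C_j-r_j$. Let $\mathrm{OPT}$ be the least total flow time at speed 1 for the realized input. We mark quantities of an optimal schedule with a star.

**Proportional Fairness.** PF chooses the $x(t)\in\sigma\mathcal P$ that maximizes $\sum_j\ln x_j$ over the $N(t)$ alive jobs. Its total flow time is $\mathrm{ALG}=\int N(t)\,dt$.

**Proposition 2.1.** *Let $m$ be a positive integer. Keep each job released in $[0,T/m]$ independently with probability $\theta$, and discard all others. The resulting instance has expected optimum at most $(\theta/m)\,\mathbb E[\mathrm{OPT}]$.*

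*Proof.* Sample all jobs with probability $\theta$, and split $[0,T]$ into $m$ equal windows. The $m$ sampled instances have the same law up to a shift. Restricting an optimal schedule to each of them gives feasible schedules of total expected cost $\theta\,\mathbb E[\mathrm{OPT}]$. ∎

### 2.3 Prices

The function $h(y)=\max_{z\in\mathcal P}y\cdot z$ on nonnegative vectors is monotone, subadditive and positively homogeneous. For a price path $y(t)$, let $H(y)=\int h(y(t))\,dt$.

The *PF prices* are $y_j(t)=1/x_j(t)$ while $j$ is alive, and $0$ otherwise. First-order optimality gives $\sum_j\sigma z_j/x_j\le N$ for all $z\in\mathcal P$, with equality at $z=x/\sigma$. Hence

$$H(y)=\frac{\mathrm{ALG}}{\sigma},\qquad \int_{r_j}^{C_j}\frac{dt}{p_jy_j(t)}=1. \tag{1}$$

### 2.4 Configurations

A *configuration* $S$ is a finite set of pairs $(i,a)$, where $i$ is a type and $a>0$ is a *level*. We regard each pair as a job of type $i$ with price $a/p_i$, and write $h(S)$ for the value of $h$ at these prices. Adding a pair cannot decrease $h(S)$. For $\phi\ge 0$, define

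$$\int_{<L}\phi(S)\,dS=\sum_{n\ge0}\ \sum_{i_1,\dots,i_n}\lambda_{i_1}\cdots\lambda_{i_n}\int_{L>a_1>\dots>a_n>0}\phi\big(\{(i_k,a_k)\}_{k\le n}\big)\,da .$$

If $\beta S$ denotes $S$ with all levels multiplied by $\beta>0$, then $h(\beta S)=\beta h(S)$ and

$$\int_{<L}\beta^{|S|}\phi(\beta S)\,dS=\int_{<\beta L}\phi(S)\,dS. \tag{2}$$

If $X$ is a Poisson process of pairs with intensity at most $\lambda_i\,da$ and levels below $L$, the Mecke formula [LP17, Theorem 4.4] gives

$$\mathbb E\sum_{S\subseteq X}\phi(S)\le\int_{<L}\phi(S)\,dS. \tag{3}$$

## 3 Formal Description of Our Results

### 3.1 Scalability of Proportional Fairness

**Theorem 3.1 (PF Is Scalable on Every Polytope).** *For every environment, every $T>0$ and every $\epsilon\in(0,1]$, PF with speed $1+\epsilon$ satisfies*
$$\mathbb E[\mathrm{ALG}]\le O(\epsilon^{-10})\,\mathbb E[\mathrm{OPT}],$$
*where the hidden constant is absolute.*

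### 3.2 The Free Energy

Define the *partition function*

$$Z(s,L)=\int_{<L}e^{-s\,h(S)}\,dS .$$

It satisfies $1\le Z(s,L)\le e^{\Lambda L}$. Theorem 3.1 follows from the next two theorems with $\eta=1/\lceil100/\epsilon\rceil$.

**Theorem 3.2 (Free Energy Bounds PF).** *Let $1/\eta\ge100$ be an integer. With speed $\sigma\ge1+100\eta$, PF satisfies*
$$\mathbb E[\mathrm{ALG}]\le\eta^{-7}\,T\ln Z(1+4\eta,T/2)+\eta^{-2}\,\mathbb E[\mathrm{OPT}].$$

**Theorem 3.3 (Free Energy Is a Lower Bound).** *Let $1/\eta\ge8$ be an integer. Then*
$$T\ln Z(1+4\eta,T/2)\le12\,\eta^{-3}\,\mathbb E[\mathrm{OPT}].$$

## 4 Proofs of Main Theorems

Throughout this section, $s=1+4\eta$ and $L=T/2$.

### 4.1 An Exchange Lemma

Condition on the set of jobs and their types. Let $\mathcal Y$ be the countable set of nonnegative price paths that have bounded support and are step functions with finitely many rational breakpoints and rational values.

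**Lemma 4.1.** *Let $c,\kappa,m,\gamma>0$ and $M=cm+1/\kappa$. For each job $j$ and each $y\in\mathcal Y$, let $\psi_j^y:[0,T]\to\mathbb R_+$ and $g_j^y:\mathbb R\to\mathbb R_+$ be Borel, with $g_j^y=0$ outside $[0,mT]$. Assume the following.*

*$(\ast)$ For each $j$ and each Borel $G:\mathbb R\to[0,\infty]$, there is a Borel $R:[0,T]\to[0,\infty]$ with $\int R\le c\int G$ such that, for all $y\in\mathcal Y$ and $d\ge0$,*
$$g_j^y\le\max\{G,\kappa d\}\text{ everywhere}\quad\Longrightarrow\quad\psi_j^y\le R+d\text{ everywhere}.$$

*Then*
$$\mathbb E\sup_{y\in\mathcal Y}\Big\{\sum_j\psi_j^y(r_j)-\gamma H(y)\Big\}\le\mathbb E\sup_{y\in\mathcal Y}\Big\{M\sum_jg_j^y(mr_j)-\gamma H(y)\Big\}.$$

*Proof.* We replace $\psi_j^y(r_j)$ by $Mg_j^y(mr_j)$ for one job at a time, and show that the expectation does not decrease.

Fix $j$ and all other release times. Let $U(y)$ be the sum of the other terms, including $-\gamma H(y)$, and let $U^*=\sup_yU(y)\ge0$. If $U^*=\infty$, there is nothing to prove. Otherwise, define

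$$\Delta(u)=\sup_y\{U(y)+Mg_j^y(u)\}-U^* .$$

This function is nonnegative and vanishes outside $[0,mT]$. Take any $y$ and put $d=U^*-U(y)$. For every $u$,

$$g_j^y(u)\le\frac{\Delta(u)+d}{M}\le\max\Big\{\frac{\Delta(u)}{cm},\ \kappa d\Big\},$$

because the middle expression is a weighted average of the two terms in the maximum.

Apply $(\ast)$ with $G=\Delta/(cm)$. It gives $U(y)+\psi_j^y(r)\le U^*+R(r)$ for all $y$ and $r$. Since $r_j$ is uniform on $[0,T]$,

$$\mathbb E\sup_y\{U(y)+\psi_j^y(r_j)\}\le U^*+\frac1{mT}\int_0^{mT}\Delta=\mathbb E\sup_y\{U(y)+Mg_j^y(mr_j)\}.\qquad∎$$

In both of our applications, $\psi_j^y$ is defined for every Borel path and is nondecreasing in $y$. The paths we substitute are bounded, compactly supported and Riemann integrable. Such a path is dominated by members of $\mathcal Y$ whose value of $H$ is arbitrarily close to its own. So the left supremum also bounds the value at that path, *however the path depends on the release times*.

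### 4.2 Proof of Theorem 3.2

We begin with the bound for a single instant.

**Lemma 4.2.** *Let $X$ be as in (3). There is a random variable $V\ge0$ with $\mathbb E[V]\le(2/\eta)\ln Z(s,L)$ such that every price vector $y$ on $X$ satisfies*
$$\big|\{(i,a)\in X: p_i\,y_{(i,a)}\ge a\}\big|\le(1+\eta)s\,h(y)+V.$$

*Proof.* Let $V=\max_{S\subseteq X}\{|S|-(1+\eta)s\,h(S)\}$. The pairs counted in the lemma form a set $S$ with $h(S)\le h(y)$, so the inequality holds.

Now let $S$ attain the maximum. We use $(1+\eta)\ln(1+\eta)\ge\eta$, the expansion $(1+\eta)^{|S|}=\sum_{S'\subseteq S}\eta^{|S'|}$, and monotonicity of $h$. They give

$$(1+\eta)^V\le(1+\eta)^{|S|}e^{-\eta s\,h(S)}\le\sum_{S'\subseteq X}\eta^{|S'|}e^{-\eta s\,h(S')}.$$

By (3) and (2), the right side has expectation at most $Z(s,\eta L)\le Z(s,L)$. Jensen's inequality finishes the proof. ∎

The next lemma bounds flow times under a fixed price path. The bound survives when prices are raised to a small fraction of the flow time itself.

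**Lemma 4.3.** *For every Borel $G:\mathbb R\to[0,\infty]$ there is a Borel function $R_G$ with $\int R_G\le(1+8\eta)\int G$ such that $F\le R_G(r)$ whenever $F>0$ and*
$$\int_r^{r+F}\frac{du}{\max\{G(u),\eta F\}}\le1. \tag{4}$$

*Proof.* We may assume $\int G<\infty$. Call a bounded open interval $I$ *heavy* if $G\ge|I|/2$ on at least half of $I$. Let $E(u)$ be the supremum of the lengths of heavy intervals containing $u$, or $0$ if there are none.

The set $\{E>z\}$ is the union of the heavy intervals longer than $z$. Any compact subset of it is covered by finitely many of them, with no point covered more than twice. Hence $|\{E>z\}|\le4\,|\{G>z/2\}|$, and so $\int E\le8\int G$. Define

$$G'=G+\eta E,\qquad R_G(r)=\Big|\Big\{t>r:\int_r^t\frac{du}{G'(u)}\le1\Big\}\Big|.$$

Suppose (4) holds. Its integrand is at least $2/F$ wherever $G<F/2$, so $(r,r+F)$ is heavy. Therefore $G'\ge\max\{G,\eta F\}$ on this interval, and $F\le R_G(r)$.

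Finally, $\int R_G$ is the area of the set $\Omega$ of pairs $r<t$ with $\int_r^tdu/G'\le1$. For fixed $t$, the integral of $1/G'(r)$ over $\{r:(r,t)\in\Omega\}$ is at most 1. The same holds with $r$ and $t$ exchanged. In particular, $G'(r)$ and $G'(t)$ are positive and finite for almost every pair in $\Omega$. Thus

$$\int R_G\le\iint_\Omega\frac12\Big(\frac{G'(t)}{G'(r)}+\frac{G'(r)}{G'(t)}\Big)\,dr\,dt\le\int G'\le(1+8\eta)\int G.\qquad∎$$

We now choose the functions for Lemma 4.1. For a path $y$, write $v_j=p_jy_j$ and define

$$\psi_j^y(r)=\max\Big\{F\in[0,T/\eta]:\int_r^{r+F}\frac{dt}{v_j(t)}\le1\Big\},$$

$$g_j^y(u)=\int_0^{T/\eta^2}\mathbf 1\big[v_j(u+\eta^2z)\ge z\big]\,dz\qquad\text{for }u\in[0,T+T/\eta].$$

Set $g_j^y=0$ elsewhere. By (1), the PF prices satisfy $\psi_j^y(r_j)=\min\{F_j,T/\eta\}$.

**Lemma 4.4.** *If $F=\psi_j^y(r)>0$, then $\int_r^{r+(1-\eta)F}du/g_j^y(u)\le1+2\eta$.*

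*Proof.* Write $g=g_j^y$, $v=v_j$ and $Q=F/\eta\le T/\eta^2$. Let $I=[r,r+(1-\eta)F]$. For $u\in I$ and $q\le Q$,

$$(q-g(u))^+\le\int_0^q\mathbf 1\big[v(u+\eta^2z)<z\big]\,dz .$$

All times $u+\eta^2z$ here lie in $[r,r+F]$. Integrating over $u\in I$ therefore gives

$$\int_I(q-g)^+\le\int_0^q\big|\{t\in[r,r+F]:v(t)<z\}\big|\,dz=\int_r^{r+F}(q-v)^+ .$$

Multiply by $2/q^3$ and integrate over $q\in(0,Q)$. We obtain $\int_I\varphi(g)\le\int_r^{r+F}\varphi(v)$, where

$$\varphi(x)=\int_0^Q\frac{2(q-x)^+}{q^3}\,dq=\frac{\big((1-x/Q)^+\big)^2}{x}.$$

Since $1/x-2/Q\le\varphi(x)\le1/x$, it follows that $\int_I1/g\le1+2F/Q=1+2\eta$. ∎

**Condition $(\ast)$ holds** with $\kappa=\eta/2$ and $c=(1+2\eta)(1+8\eta)/(1-\eta)\le e^{12\eta}$. Given $G$, take $R=R_{(1+2\eta)G}/(1-\eta)$, so that $\int R\le c\int G$.

Suppose $g_j^y\le\max\{G,\kappa d\}$, and let $F=\psi_j^y(r)$. If $F\le d$, we are done. Otherwise $g_j^y\le\max\{G,\eta F/2\}$. Put $F'=(1-\eta)F$ and note that $(1+2\eta)\eta F/2\le\eta F'$. Lemma 4.4 then gives (4) for the function $(1+2\eta)G$ and the length $F'$. Hence $F\le R(r)$.

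**Applying the exchange lemma.** Take $m=2/\eta^2$ and $\gamma=1+20\eta$. Then $M/m=c+\eta\le e^{13\eta}$. Consequently,

$$M\le3/\eta^2,\qquad (M/m)(1+\eta)s\le e^{18\eta}\le\gamma.$$

For each time $t$, give job $j$ the level $a_j=t/m-r_j$. Let $X_t$ consist of the jobs with $0<a_j<T/m$. Without the conditioning on the jobs, $X_t$ is a Poisson process as in (3). Let $V_t$ be its variable from Lemma 4.2.

Substitute $t=mr_j+\eta^2z$ in the definition of $g_j^y(mr_j)$. Only times $t\le2T+T/\eta\le2T/\eta$ contribute, and the indicator becomes $p_j\cdot\eta^2y_j(t)/m\ge a_j$. Lemma 4.2, applied to the prices $\eta^2y(t)/m$, gives for every $y\in\mathcal Y$

$$M\sum_jg_j^y(mr_j)\le\frac M{\eta^2}\int_0^{2T/\eta}\Big((1+\eta)s\,\frac{\eta^2}m\,h(y(t))+V_t\Big)dt\le\gamma H(y)+\frac M{\eta^2}\int_0^{2T/\eta}V_t\,dt .$$

Let $Y=\sup_{y\in\mathcal Y}\{\sum_j\psi_j^y(r_j)-\gamma H(y)\}$. Lemma 4.1 yields

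$$\mathbb E[Y]\le\frac3{\eta^4}\cdot\frac{2T}\eta\cdot\frac2\eta\ln Z(s,L)=12\,\eta^{-6}\,T\ln Z(s,L). \tag{5}$$

It remains to handle the jobs that outlive the cutoff $T/\eta$. From now on, $y$ denotes the PF prices. Call job $j$ *long* if $F_j>\max\{T,F_j^*\}/\eta$.

**Lemma 4.5.** *The long jobs have total flow time at most $32\eta\,H(y)$.*

*Proof.* The average of the optimal rates over $[0,4\eta t]$ lies in $\mathcal P$. It gives rate $p_j/(4\eta t)$ to every job with $C_j^*\le4\eta t$. Hence

$$\sum_{j:\,C_j^*\le4\eta t}\frac{v_j(t)}t\le4\eta\,h(y(t)). \tag{6}$$

A long job has $C_j^*\le T+F_j^*\le2\eta F_j$. It therefore appears in (6) throughout the second half of its life, where also $t\le2F_j$. By (1) and Cauchy–Schwarz, the integral of $v_j$ over this half is at least $F_j^2/4$. So the job contributes at least $F_j/8$ to the integral of the left side of (6). ∎

A job that is not long has $F_j=\psi_j^y(r_j)$ or $F_j\le F_j^*/\eta$. Combining this with Lemma 4.5 and (1), we get

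$$\mathrm{ALG}\le\big(\gamma H(y)+Y\big)+32\eta H(y)+\frac{\mathrm{OPT}}\eta=\frac{1+52\eta}\sigma\,\mathrm{ALG}+Y+\frac{\mathrm{OPT}}\eta .$$

The quantity $\mathrm{ALG}$ is finite almost surely, and $1-(1+52\eta)/\sigma\ge24\eta$. Thus $24\eta\,\mathrm{ALG}\le Y+\mathrm{OPT}/\eta$. Taking expectations and using (5) proves Theorem 3.2. ∎

### 4.3 Proof of Theorem 3.3

For $\theta\in(0,1]$, let $Z_\theta=\int_{<L}\theta^{|S|}e^{-sh(S)}dS$. Let $\pi_\theta$ be the probability distribution on configurations with density $\theta^{|S|}e^{-sh(S)}/Z_\theta$. We will prove

$$\mathbb E_{\pi_\theta}|S|\le\frac{12\,\theta}{\eta^3T}\,\mathbb E[\mathrm{OPT}]. \tag{7}$$

This implies the theorem, because $Z_0=1$, $Z_1=Z(s,L)$ and $\frac d{d\theta}\ln Z_\theta=\mathbb E_{\pi_\theta}|S|/\theta$.

We first show how to sample from $\pi_\theta$. Define $W_a(S)=\int_{<a}\theta^{|S'|}e^{-sh(S\cup S')}dS'$.

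**Lemma 4.6.** *Scan a Poisson process of intensity $\theta\lambda_i\,da$ in decreasing order of level, from $L$ to $0$. If $S$ is the set accepted so far, accept $(i,a)$ with probability $W_a(S\cup\{(i,a)\})/W_a(S)$. The final set has law $\pi_\theta$.*

*Proof.* The ratio is at most 1 because $h$ is monotone. Splitting off the highest pair of $S'$ gives

$$\partial_aW_a(S)=\sum_i\theta\lambda_iW_a(S\cup\{(i,a)\}).$$

So the total acceptance rate at level $a$ is $\partial_a\ln W_a(S)$. The probability of no acceptance between $a$ and $a'<a$ is therefore $W_{a'}(S)/W_a(S)$.

Consider accepted levels $a_1>\dots>a_n$. Put $a_0=L$ and $a_{n+1}=0$, and let $S_k$ be the first $k$ accepted pairs. The density of this outcome with respect to $dS$ is

$$\prod_{k=1}^n\theta\,\frac{W_{a_k}(S_k)}{W_{a_k}(S_{k-1})}\ \prod_{k=0}^n\frac{W_{a_{k+1}}(S_k)}{W_{a_k}(S_k)}=\theta^n\frac{W_0(S_n)}{W_L(\emptyset)}=\frac{\theta^ne^{-sh(S_n)}}{Z_\theta}.\qquad∎$$

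**Lemma 4.7.** $s\,\mathbb E_{\pi_\theta}h(S)\le\mathbb E_{\pi_\theta}|S|$.

*Proof.* For $\beta\in(0,1)$, equation (2) gives

$$\int_{<L}\theta^{|S|}e^{-\beta sh(S)}dS=\int_{<\beta L}(\theta/\beta)^{|S|}e^{-sh(S)}dS.$$

Enlarge the domain on the right to levels below $L$ and divide by $Z_\theta$. This gives

$$1+(1-\beta)s\,\mathbb E\,h(S)\le\mathbb E\,e^{(1-\beta)sh(S)}\le\mathbb E\,\beta^{-|S|}.$$

Subtract 1, divide by $1-\beta$, and let $\beta\uparrow1$. The limit is justified because $|S|$ is dominated by a Poisson variable, by Lemma 4.6. ∎

**A persistent price path.** Keep each arriving job independently with probability $\theta$. Below, "job" means a kept job. For $k\ge1$, let $b_k=2^{-k}L$, and call the intervals $[lb_k,(l+1)b_k)$ with $l\in\mathbb Z$ the *$k$-blocks*. For $r\in[lb_k,(l+1)b_k)$, define

$$B_k(r)=[(l+2)b_k,(l+3)b_k),\qquad a_k(r)=b_k+(r-lb_k)\in[b_k,2b_k).$$

At a time $t\in[T/2,T)$, the *candidates* are the pairs $(j,k)$ with $t\in B_k(r_j)$. Such a candidate has the type of $j$ and the level $a_k(r_j)$.

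Let $\ell_k$ be the left end of the $k$-block containing $t$. The candidates of scale $k$ are the jobs released in the window $[\ell_k-2b_k,\ell_k-b_k)$. These windows are disjoint, since $\ell_{k+1}-2b_{k+1}\ge\ell_k-b_k$, and they lie in $[0,T]$. The map $a_k$ translates the $k$th window onto $[b_k,2b_k)$, and these ranges partition $(0,L)$. So at each time $t$, the candidates form a Poisson process of intensity $\theta\lambda_i\,da$, and no job occurs twice.

Give each pair $(j,k)$ one independent uniform random number. At each time $t$, use these numbers to run the scan of Lemma 4.6, and let $S(t)$ be the accepted set. It has law $\pi_\theta$.

The decision on $(j,k)$ depends only on candidates of scales at most $k$. Blocks are nested, so these candidates do not change during $B_k(r_j)$. Hence **a candidate is accepted either throughout its block or not at all**.

Set $y_j(t)=a_k(r_j)/p_j$ while $(j,k)$ is accepted, and $y_j(t)=0$ otherwise. Then $H(y)=\int_{T/2}^Th(S(t))\,dt$. The path is Riemann integrable, because the jumps of $y_j$ accumulate only at $r_j$.

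**Applying the exchange lemma.** For any path $y$, define

$$g_j^y(u)=\inf_{t\ge u}\Big\{p_jy_j(t)+\frac2\eta(t-u)\Big\}\qquad\text{for }u\in[0,T],$$

$$\psi_j^y(r)=\sum_{k\ge1}\big|\{u\in B_k(r):g_j^y(u)\ge a_k(r)\}\big|,$$

with $g_j^y=0$ outside $[0,T]$.

Condition $(\ast)$ holds with $c=1$ and $\kappa=1/2$. Given $G$, let $R(r)$ be the sum defining $\psi_j^y(r)$ with $G$ in place of $g_j^y$. For fixed $u$ and $k$, the level $a_k(r)$ traverses $[b_k,2b_k)$ once as $r$ ranges over the times with $u\in B_k(r)$. Hence

$$\int R\le\iint\mathbf 1[0<a\le G(u)]\,da\,du=\int G.$$

If $g_j^y\le\max\{G,d/2\}$, then $\psi_j^y(r)-R(r)$ is at most the total length of the blocks $B_k(r)$ with $a_k(r)\le d/2$. These blocks have $b_k\le d/2$, so their total length is at most $d$.

Take $m=2/\eta$ and $\gamma=1+\eta$. Then $M=m+2=\gamma m\le3/\eta$. We bound the two sides of Lemma 4.1 in turn.

*The right side.* Only the set $J'$ of jobs released by time $T/m$ contributes. Let $x^*$ be an optimal schedule for $J'$. The rates $x^*(t/m)\in\mathcal P$ give job $j$ work $mp_j$ during $[mr_j,mC_j^*]$. For $t$ in this interval,

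$$g_j^y(mr_j)\le p_jy_j(t)+(2/\eta)\,mF_j^*.$$

Multiply by $x_j^*(t/m)/p_j$, integrate over $t$, and sum over $J'$. For every $y$, this gives

$$m\sum_jg_j^y(mr_j)\le H(y)+(2/\eta)\,m^2\,\mathrm{OPT}(J').$$

Now multiply by $\gamma$ and use Proposition 2.1. The right side of Lemma 4.1 has expectation at most

$$(2/\eta)\,Mm\,\mathbb E[\mathrm{OPT}(J')]\le6\,\theta\,\eta^{-2}\,\mathbb E[\mathrm{OPT}].$$

*The left side.* Substitute the persistent path. Suppose $(j,k)$ is accepted, and let $u$ lie in the first $1-\eta$ fraction of $B_k(r_j)$. For $t\ge u$ inside the block, $p_jy_j(t)=a_k(r_j)$. For $t$ beyond the block, $(2/\eta)(t-u)\ge2b_k>a_k(r_j)$. So $g_j^y(u)\ge a_k(r_j)$, and therefore

$$\sum_j\psi_j^y(r_j)\ge(1-\eta)\int_{T/2}^T|S(t)|\,dt .$$

By Lemma 4.7, the left side of Lemma 4.1 has expectation at least

$$\frac T2\Big(1-\eta-\frac{1+\eta}{1+4\eta}\Big)\mathbb E_{\pi_\theta}|S|\ge\frac{\eta T}2\,\mathbb E_{\pi_\theta}|S|,$$

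where the last step uses $\eta\le1/8$. Comparing the two sides proves (7), and with it Theorem 3.3. ∎

## 5 Applications of the Theorems

Each setting of Section 1.3 is an environment in the sense of Section 2.2. Jobs of one type have the same resource vector, or are parallel edges or matroid elements, or share a vertex, or request the same page. Theorem 3.1 therefore applies to all of them.

### 5.1 Networks at Unit Speed

Running at speed $1+\epsilon$ with arrival rates $(1+\epsilon)\lambda$ is a time rescaling of running at speed 1 with rates $\lambda$. So the theorem can be stated without speed augmentation.

**Corollary 5.1.** *At unit speed, the mean flow time of PF with rates $\lambda$ on $[0,(1+\epsilon)T]$ is at most $O(\epsilon^{-10})$ times the optimal offline mean flow time with rates $(1+\epsilon)\lambda$ on $[0,T]$.*

### 5.2 Balanced Fairness and the Optimal Delay

Let $N^*=\sup_T\mathbb E[\mathrm{OPT}]/T$ be the optimal long-run mean number of jobs at unit speed. Let $\mathcal P^\circ=\{y\ge0:h(y)\le1\}$. For $n$ jobs, $\int e^{-sh(y)}dy=n!\,\mathrm{vol}(\mathcal P^\circ)/s^n$. Hence

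$$Z(s,\infty)=\sum_{n\ge0}(\Lambda/s)^n\;\mathbb E\big[p_1\cdots p_n\,\mathrm{vol}(\mathcal P^\circ)\big],$$

where the $n$th expectation is over $n$ independent random jobs. Letting $T\to\infty$ in Theorem 3.3 gives

$$\ln Z(1+4\eta,\infty)\le12\,\eta^{-3}N^*. \tag{8}$$

Balanced Fairness [BP03] gives a converse. Put $\Phi(\emptyset)=1$, and let $\Phi(J)$ be the least number with $(\Phi(J\setminus j))_{j\in J}\in\Phi(J)\,\mathcal P$. At speed $\sigma$, job $j$ receives rate $\sigma\Phi(J\setminus j)/\Phi(J)$, where $J$ is the alive set.

We use the following product-form theorem for finitely many types [BP03, Zac07]. The numbers $n_i$ of alive jobs have a stationary law proportional to $\Phi(J)\prod_i(\lambda_ip_i/\sigma)^{n_i}/n_i!$, provided that the sum $\Gamma(\sigma)$ of these weights is finite.

**Corollary 5.2.** *Suppose there are finitely many types and $Z(s,\infty)<\infty$. For $\eta\in(0,1]$, Balanced Fairness at speed $(1+\eta)s$ holds at most $(2/\eta)\ln Z(s,\infty)$ jobs on average. In particular, it holds $O(\epsilon^{-4})N^*$ jobs on average at speed $1+\epsilon$.*

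*Proof.* Let $\Psi(J)=\int_{\mathbb R_+^J}e^{-h(y)}dy$. Integrating in $y_j$ gives $\Psi(J\setminus j)=\int(\partial_jh)\,e^{-h}dy$. Since $\nabla h\in\mathcal P$ almost everywhere, $(\Psi(J\setminus j))_j\in\Psi(J)\,\mathcal P$.

By induction, $\Phi\le\Psi$, and so $\Gamma(s)\le Z(s,\infty)$. At speed $(1+\eta)s$, the stationary number $N$ of jobs satisfies

$$\mathbb E\,(1+\eta)^N=\Gamma(s)/\Gamma((1+\eta)s)\le Z(s,\infty).$$

Jensen's inequality gives the first claim, and (8) gives the second. ∎

Together, (8) and Corollary 5.2 give the characterization of the optimal delay announced in Section 1.1.

## 6 Other Related Work

Size-based priority rules can be unstable in networks at low load [VBN05], which is a queueing counterpart of Appendix C. Neely [Nee09] proves delay bounds independent of the number of users for MaxWeight on a wireless downlink. Mari, Pawłowski, Ren and Sankowski [MPRS24] use a ratio of expectations under Poisson arrivals to study online aggregation with delays. Their algorithm pays for each service, whereas ours allocates a fixed capacity.

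## A Extra Speed Is Necessary

**Proposition A.1.** *For every $\epsilon\in(0,1/2]$ there are an environment and a horizon for which every online algorithm with speed $\sigma=1+\epsilon$ has $\mathbb E[\mathrm{ALG}]=\Omega(1/\epsilon)\,\mathbb E[\mathrm{OPT}]$. This holds even if the algorithm is randomized and knows all sizes and rates.*

*Proof.* Use broadcast scheduling with $K$ pages and unit sizes. The constraint is that the maximum rates on the pages sum to at most 1. Each page has arrival rate $\lambda/K$, where $\lambda=1+2\epsilon$. Let $T=K^2$, with $K$ large in terms of $\epsilon$.

*Online.* Call a request *fresh* if it finds no alive request for its page. The expected number of other requests is at most $(\lambda/K)\,\mathbb E[\mathrm{ALG}]$. If $\mathbb E[\mathrm{ALG}]\le\epsilon KT/4$, the number $X$ of fresh requests therefore has $\mathbb E[X]\ge\sigma T+\epsilon T/2$.

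Fresh requests for one page are never alive together, so all fresh requests receive total rate at most $\sigma$. Thus $\mathrm{ALG}\ge((X-\sigma T)^+)^2/(2\sigma)$. Jensen's inequality gives $\mathbb E[\mathrm{ALG}]\ge\epsilon^2T^2/12$, a contradiction for large $K$. Hence $\mathbb E[\mathrm{ALG}]>\epsilon KT/4$.

*Offline.* Continue the arrivals beyond $T$ with dummy requests. A *leader* is a request whose page is not requested in the next $B=8\epsilon K$ time units. Leaders occur at rate $\lambda e^{-8\epsilon\lambda}\le1-\epsilon$. The expected wait from a request until the first leader of its page, itself included, is at most $B(e^{8\epsilon\lambda}-1)=O(\epsilon^2K)$.

Cut time into slots of length $b=\lceil\epsilon^2K\rceil\le B$. Pages are independent, and each has at most one leader per slot. By Chernoff bounds, with probability $1-e^{-\Omega_\epsilon(K)}$, every slot before $2T$ has at most $b$ leaders and every page has a leader in $[T,2T-b]$.

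In that case, broadcast each leader's page in the following slot. Otherwise, serve the $n$ requests one by one at cost at most $n^2$. Altogether, $\mathbb E[\mathrm{OPT}]=O(\epsilon^2KT)$. ∎

## B Weighted Proportional Fairness Is Not Scalable

Weighted PF maximizes $\sum_jw_j\ln x_j$, and the objective is now $\sum_jw_jF_j$.

**Proposition B.1.** *Under Poisson arrivals, weighted PF has an unbounded ratio at every speed $\sigma<2$.*

*Proof.* Choose $\phi\in(0,1)$ and $0<\lambda_2<\lambda_1$ with $(1+\phi)\lambda_1<1$ and $\delta:=\lambda_1+\lambda_2-\sigma>0$. There are $K$ groups, all sizes are 1, and $T=K^2$. In each group, *heavy* jobs of weight 1 arrive at rate $\lambda_1/K$, and *light* jobs of weight $1/K$ arrive at rate $\lambda_2/K$. If $\alpha_i$ and $\beta_i$ are the total heavy and light rates in group $i$, the constraint is

$$\sum_i\big((1-\phi)\max\{\alpha_i,\beta_i\}+\phi(\alpha_i+\beta_i)\big)\le1.$$

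*Offline.* Match each arriving heavy job with a waiting light job of its group, if there is one. Serve these pairs and unmatched heavy jobs in arrival order, each in time $1+\phi$. This is a stable M/D/1 queue, and the unmatched light jobs of a group form a stable M/M/1 queue. Clearing the leftovers after $T$ has expected cost $O(K)$. So $\mathbb E[\mathrm{OPT}]=O(T)$, uniformly in $K$.

*Weighted PF.* Suppose $\mathbb E[\mathrm{ALG}]\le CT$ for all $K$. Let $n_i$ be the number of alive light jobs in group $i$, and let $W$ be the total alive weight. Every subgradient of the constraint has all coordinates at least $\phi$. The optimality conditions therefore give $x_j\le\sigma w_j/(\phi W)$. While a heavy job is alive, $W\ge1$, and so $\beta_i\le\sigma n_i/(\phi K)$.

Let $O=\int\sum_i\min\{\alpha_i,\beta_i\}\,dt$. A heavy job of group $i$ contributes at most $\min\{1,\int_{r_j}^{C_j}\beta_i\}$ to $O$. For any $F_0>0$, at most $CT/F_0$ heavy jobs have flow time above $F_0$, in expectation. The values of $n_i$ seen by arriving heavy jobs have expected sum at most $\lambda_1\mathbb E[\mathrm{ALG}]\le CT$. Adding the light arrivals of the next $F_0$ time units, we get

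$$\mathbb E[O]\le\frac{CT}{F_0}+\frac{\sigma F_0(C+F_0)T}{\phi K}\le\frac{\delta T}4$$

for $F_0=8C/\delta$ and large $K$.

The total work done by time $t$ is at most $\sigma t+O$. So the expected backlog is at least $\delta T/4$ throughout $[T/2,T]$. This gives $\mathbb E[\mathrm{ALG}]\ge\delta T^2/(8K)=\delta KT/8$, a contradiction for large $K$. ∎

## C Poisson Arrivals Do Not Rescue Gradient Descent

We adapt the broadcast example of [CIP25]. There are two types, both of unit size and weight. *Shared* jobs arrive at rate $\mu$, and *private* jobs at rate $1/4$. The largest shared rate plus the sum of the private rates is at most 1.

Gradient descent on the fractional residual optimum serves only shared jobs whenever two of them are alive. At speed $\sigma$, each job stays for at least $1/\sigma$. So at any time $t\in[1/\sigma,T]$, private jobs are served with probability at most $(1+\mu/\sigma)e^{-\mu/\sigma}$.

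Choose $\mu$ so that this probability is at most $1/(8\sigma)$. The expected private backlog at time $t\le T$ is then at least $t/8-1$, and the expected cost is $\Omega(T^2)$. Splitting the capacity equally between the two types costs only $O(\mu T)$.
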